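\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}{Definition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\var}{Var}

\title{The constant in Janson's inequality and\\ lower tails of subgraph counts in $G(n,p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ count the copies of a fixed graph $H$ in $G(n,p)$, where $p\to0$ lies above the threshold for the appearance of $H$. We find the first-order asymptotics of $\ln\Pr[X\le\eta\E X]$ for every $H$, every fixed $0\le\eta<1$ and every $p$ outside finitely many windows $p=\Theta(n^{-\alpha})$. For $\eta=0$ the constant is governed by a hypergraph Tur\'an density. We deduce this from an asymptotically sharp form of Janson's inequality for general set systems of bounded rank, whose two extreme cases are the Poisson and the mean-field approximations. For $\eta\to1$ the lower tail is Gaussian, with no exceptional windows.
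\end{abstract}

\section{Introduction}

Let $X$ be the number of copies of a fixed graph $H$ in the binomial random graph $G(n,p)$. Vu~\cite{Vu} asked when a deviation of $X$ by $\lambda$ standard deviations has probability at most $e^{-c\lambda^2}$, and Wolfovitz~\cite{W} found a range in which this holds for triangles in sparse graphs. Much has since been learned about the upper tail~\cite{HMS,AOG,CHMS}. Our subject is the lower tail. There Janson's inequality gives the sub-Gaussian bound for all $\lambda$ when $p\le1/2$, and the problem that remains is to find the constant.

\begin{question}\label{q}
Given $H$, $p\to0$ and $\eta<1$, what is the asymptotic value of
\[
\Lambda(\eta):=-\ln\Pr[X\le\eta\E X]\,?
\]
In particular, how likely is $G(n,p)$ to be $H$-free?
\end{question}

By a subgraph $F$ of $H$ we mean a nonempty set of $e_F$ edges together with the $v_F$ vertices they cover. Put $\mu_F:=n^{v_F}p^{e_F}$ and $\Phi:=\min_F\mu_F$, and let $h(x):=x\ln x-x+1$, with $h(0)=1$. For fixed $\eta$ and $\Phi\to\infty$, the order of $\Lambda(\eta)$ is $\Phi$. This is due to Janson, \L uczak and Ruci\'nski~\cite{JLR90} for $\eta=0$, and to Janson~\cite{J} and Janson and Warnke~\cite{JW} in general. When $H$ itself is the only minimizer of $\mu_F$, even up to constant factors, the Poisson formula $\Lambda(\eta)\sim h(\eta)\E X$ holds~\cite{J,JW}. When single edges are the only minimizers, Kozma and Samotij~\cite{KS} showed that $\Lambda(\eta)$ is given by a mean-field variational problem, which is studied in~\cite{Z,Ch,HL}. Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS,JPPS2} and Kwan and Pham~\cite{KP} treated critical windows in which these two behaviours meet, such as $p=\Theta(n^{-1/2})$ for triangles.

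For a general $H$ there are polynomially long ranges of $p$ in which the minimizer is neither an edge nor $H$. Bounds for these ranges are given in~\cite{JW}, but as far as we know even the existence of the constant has been open. We answer Question~\ref{q} in all of them, by means of a theorem about arbitrary set systems.

Let $R$ be a random subset of a finite set $\Omega$, containing each element independently with probability $p$. Let $\cH$ be a nonempty family of nonempty subsets of $\Omega$, each of size at most $k$, with weights $c_A>0$. Put $X:=\sum_{A\in\cH}c_A\one[A\subseteq R]$ and define $\Lambda(\eta)$ as above. Let $\bA$ be the random member of $\cH$ that equals $A$ with probability $c_Ap^{|A|}/\E X$. For nonempty $S\subseteq\Omega$ define
\[
d(S):=p^{-|S|}\Pr[S\subseteq\bA],\qquad\text{and let}\qquad
\kappa:=\max_{\emptyset\ne S'\subsetneq S}\min\{d(S'),d(S)\}.
\]
Thus $d(S)\E X$ is the expected contribution to $X$ of the members containing $S$, given $S\subseteq R$.

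A \emph{weighting} $w$ assigns a number $w_S\in[0,1]$ to every nonempty $S\subseteq\Omega$. One should think of making $S$ less likely by the factor $w_S$, at the cost that a Poisson variable would pay. Define
\[
I(w):=\sum_Sp^{|S|}h(w_S),\qquad t(w):=\E\prod_{\emptyset\ne S\subseteq\bA}w_S,\qquad
\Psi(\eta):=\min\{I(w):t(w)\le\eta\},
\]
with $\Psi(\eta):=\Psi(0)$ for $\eta<0$. Our main result says that $\Lambda$ and $\Psi$ agree at every scale between $1$ and $1/\kappa$.

\begin{theorem}\label{thm:main}
For every $k$ and $\epsilon>0$ there is $\delta>0$ with the following property. Suppose that $p\le\delta$, $L\ge1/\delta$ and $\kappa L\le\delta$, and let $\eta\in[0,1]$.
\begin{itemize}
\item[(i)] If $\Lambda(\eta)\le L$, then $\Lambda(\eta)\ge\Psi(\eta+\epsilon)-\epsilon L$.
\item[(ii)] If $\Psi(\eta-\epsilon)\le L$, then $\Lambda(\eta)\le\Psi(\eta-\epsilon)+\epsilon L$.
\end{itemize}
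\end{theorem}

The hypothesis asks only that no two nested sets both have $d(S)$ of order $1/L$ or more. The setting of~\cite{KS} is the one in which only singletons have such large $d(S)$. In the Poisson setting only the members of $\cH$ do.

The hypothesis holds for most $p$. Suppose that all members of $\cH$ have size $k$, and let $d_i:=\max_{|S|=i}d(S)$. The exponent in Janson's inequality is at least of order $1/\max_id_i$, while $\kappa$ is at most the second largest $d_i$. Since $d_ip^i$ does not depend on $p$, the two largest $d_i$ are comparable only for $p$ in at most $\binom k2$ windows of bounded multiplicative width.

We return to subgraph counts. The function $f(\alpha):=\min_F(v_F-\alpha e_F)$ is decreasing and piecewise linear. Let $\alpha_s$ be its zero, so that $n^{-\alpha_s}$ is the threshold for the appearance of $H$. Let $0=\alpha_0<\dots<\alpha_s$ split $[0,\alpha_s]$ into the maximal intervals on which $f$ is linear. A \emph{phase} is a range $n^{-\alpha_j}\ll p\ll n^{-\alpha_{j-1}}$.

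Fix a phase, and write $f(\alpha)=v_*-\alpha e_*$ on its interval. Call the subgraphs $J_1,\dots,J_\ell$ of $H$ with $v_*$ vertices and $e_*$ edges \emph{critical}, and call a copy in $K_n$ of any of them a \emph{block}. Let $Y$ be the number of blocks in $G(n,p)$. Let $\theta_i$ be the proportion of the blocks that are isomorphic to $J_i$, divided by the number of critical subgraphs isomorphic to $J_i$. These numbers do not depend on $n$, and they sum to $1$.

A \emph{kernel} $W$ is a family of measurable functions $W_i:[0,1]^{V(J_i)}\to[0,1]$ such that $W_i(x\circ\sigma)=W_j(x)$ for every isomorphism $\sigma:J_i\to J_j$, automorphisms included. Put
\[
\bar I(W):=\sum_{i=1}^{\ell}\theta_i\int h(W_i),\qquad
t(W):=\int_{[0,1]^{V(H)}}\prod_{i=1}^{\ell}W_i(x|_{V(J_i)})\,dx .
\]
Let $\rho(\eta):=\inf\{\bar I(W):t(W)\le\eta\}$ for $\eta>0$, and $\rho(0):=\lim_{\eta\downarrow0}\rho(\eta)$. Finally, let $\pi_N$ be the largest proportion of the blocks of $K_N$ that can be selected so that no copy of $H$ has all its critical subgraphs selected. Deleting a random vertex shows that $\pi_N$ is nonincreasing. Its limit $\pi$ is the Tur\'an density of the configuration formed by $J_1,\dots,J_\ell$.

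\begin{theorem}\label{thm:sub}
For every graph $H$, every phase and every fixed $\eta\in[0,1)$,
\[
\Pr[X\le\eta\E X]=\exp\big(-(\rho(\eta)+o(1))\,\E Y\big).
\]
Moreover:
\begin{itemize}
\item[(a)] $\rho(0)=1-\pi$.
\item[(b)] The infimum defining $\rho(\eta)$ is attained by a constant kernel if $\eta$ is close enough to $1$. This is so for all $\eta>0$ if the critical subgraphs are vertex-disjoint, as they are whenever $\Phi=O(n)$. In these cases $\rho(\eta)=h(\eta^{1/\ell})$ if the critical subgraphs are isomorphic.
\end{itemize}
\end{theorem}

When the blocks are edges, (a) is known from the container method~\cite{BMS,ST}, and the first claim of (b) is due to Zhao~\cite{Z}.

Tur\'an densities do matter in the sparser phases. Form $H$ from two copies of $K_{2,3}$ by identifying a vertex of degree $3$ in one with a vertex of degree $2$ in the other. For $n^{-2/3}\ll p\ll n^{-3/5}$ the blocks are the copies of $K_{2,3}$. Their number is approximately Poisson, and yet
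\begin{equation}\label{eq:ex}
-\ln\Pr[G(n,p)\text{ is $H$-free}]=\Big(1-\frac{108}{3125}+o(1)\Big)\frac{n^5p^6}{12}.
\end{equation}
So being $H$-free is exponentially more likely than being $K_{2,3}$-free. Since $\rho(\eta)=h(\sqrt\eta)$ near $\eta=1$ and $\rho(0)<h(0)$, the function $\rho$ is not analytic on $(0,1)$.

Smaller deviations need no hypothesis on $\kappa$. In the setting of Theorem~\ref{thm:main}, let $d_{\max}:=\max_Sd(S)$.

\begin{theorem}\label{thm:gauss}
Fix $k$. If $p\to0$, $\lambda\to\infty$ and $\lambda\,d_{\max}\,\E X=o(\var(X)^{1/2})$, then
\[
\Pr[X\le\E X-\lambda\var(X)^{1/2}]=e^{-(1/2+o(1))\lambda^2}.
\]
\end{theorem}

Estimates of this kind appear in~\cite{JW} under further assumptions. For subgraph counts, both $d_{\max}$ and $\var(X)/(\E X)^2$ have order $1/\Phi$, so the range is $1\ll\lambda\ll\Phi^{1/2}$. A fixed $\eta$ corresponds to $\lambda=\Theta(\Phi^{1/2})$. Hence Theorems~\ref{thm:sub} and~\ref{thm:gauss} together cover the whole lower tail in every phase.

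To prove Theorem~\ref{thm:main} we condition on the lower tail and expose a small random part of $\Omega$, so as to remove correlations. This idea, and the use of Harris's inequality to keep the conditional probabilities bounded, come from Kozma and Samotij~\cite{KS}. We expose the random set in rounds, in the spirit of~\cite{W}, and decouple whole sets by an $L^2$ martingale argument.

\subsection{The inequalities of Harris and Janson}

Let the elements of $R$ be chosen independently, with arbitrary probabilities. Harris's inequality~\cite{Ha} says that two decreasing functions of $R$ have nonnegative covariance. Let $Z=\sum_ac_a\one[S_a\subseteq R]$ with $c_a\ge0$, and put
\[
\bar\Delta:=\sum_{(a,b):\,S_a\cap S_b\ne\emptyset}c_ac_b\Pr[S_a\cup S_b\subseteq R].
\]
Janson's inequalities~\cite{J,JLR90} (see also~\cite[Section~2.2]{JLR}) state that, for $u>0$,
\begin{align}
\Pr[Z\le\E Z-u]&\le\exp\big(-u^2/(2\bar\Delta)\big),\label{eq:j1}\\
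\Pr[\text{no $S_a$ lies in $R$}]&\le\exp\Big(-\sum_a\Pr[S_a\subseteq R]+\sum_{a\ne b:\,S_a\cap S_b\ne\emptyset}\Pr[S_a\cup S_b\subseteq R]\Big).\label{eq:j2}
\end{align}
Inequality~\eqref{eq:j1} is usually stated with unit weights. The general case follows by repeating sets, scaling and continuity. Empty sets $S_a$ only shift $Z$ by a constant.

\section{Proof of Theorem~\ref{thm:main}}

We may assume $\epsilon\le1$. Fix $\beta>0$ and an integer $M\ge2$, depending only on $k$ and $\epsilon$, such that
\begin{equation}\label{eq:const}
2^{k+1}\beta\le\epsilon^2/4,\qquad\beta^{-1/3}\ge2^{k+2},\qquad\beta^{1/3}+k/M+2^{k+1}M^{-1/2}\le\epsilon/5 .
\end{equation}
In this section asymptotic notation refers to $\delta\to0$ with $k$ and $\epsilon$ fixed, uniformly in everything else.

Call a nonempty set $S$ \emph{heavy} if $d(S)\ge\beta/L$, and \emph{light} otherwise. The letters $B$ and $B'$ always denote heavy sets, and $B\sim B'$ means that they are distinct and intersect. Heavy sets have at most $k$ elements. Since $\kappa<\beta/L$, every nonempty proper subset and every proper superset $S$ of a heavy set has $d(S)\le\kappa$. In particular, no heavy set contains another.

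As $\bA$ has at most $2^k$ subsets,
\begin{equation}\label{eq:mass}
\sum_Sp^{|S|}d(S)\le2^k,\qquad\text{and hence}\qquad\sum_Bp^{|B|}=O(L).
\end{equation}
In the same way $\sum_{B'\supseteq S}p^{|B'|}d(B')\le2^kp^{|S|}d(S)$ for every nonempty $S$. Apply this to the nonempty proper subsets $S$ of a fixed $B$. We get
\begin{equation}\label{eq:overlap}
\sum_{B':\,B'\sim B}p^{|B'\setminus B|}\le4^k\kappa L/\beta=o(1),\qquad\text{and hence}\qquad\sum_{B\sim B'}p^{|B\cup B'|}=o(L).
\end{equation}

Light sets are of little use to a weighting. Suppose that $I(w)\le L$, and that $w'$ is obtained from $w$ by resetting to $1$ the values on a family $\mathcal S$ of sets with $d(S)\le b/L$. Then $I(w')\le I(w)$. By the Cauchy--Schwarz inequality, \eqref{eq:mass} and the bound $h(x)\ge(1-x)^2/2$ on $[0,1]$,
\begin{equation}\label{eq:reset}
t(w')-t(w)\le\sum_{S\in\mathcal S}p^{|S|}d(S)(1-w_S)\le(2^kb/L)^{1/2}(2L)^{1/2}=(2^{k+1}b)^{1/2}.
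\end{equation}

Let $\cE$ be the decreasing event $X\le\eta\E X$. The weighting that proves (i) is produced by the following process, whose probability and expectation we denote by $\Pr^*$ and $\E^*$.

\begin{definition}\label{def}
Draw $R$ from its distribution conditioned on $\cE$. Independently of $R$ and of each other, colour the elements of $\Omega$. Each colour $i\in\{1,\dots,M\}$ has probability $\gamma:=M^{-2}$, and otherwise the element stays uncoloured. Let $U_i$ be the set of elements of colour at most $i$, with $U_0=\emptyset$. In round $i$ we learn $U_i$ and $R\cap U_i$, and $\cF_i$ is all that has been learned by then. For $S$ disjoint from $U_i$ put
\[
q_i(S):=p^{-|S|}\,{\Pr}^*[S\subseteq R\mid\cF_i].
\]
Choose $\tau$ uniformly from $\{0,\dots,M-1\}$, independently of the rest. Set $w_B:=q_\tau(B)$ for heavy $B$ disjoint from $U_\tau$, and $w_S:=1$ for all other sets.
\end{definition}

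Given $R\cap U_i$, the event $\cE$ is a decreasing event of the remaining elements. So Harris's inequality gives $0\le q_i(S)\le1$, and $w$ is a weighting. The next lemma is the heart of the proof.

\begin{lemma}\label{lem}
If $\Pr[\cE]\ge e^{-L}$, then the weighting in Definition~\ref{def} satisfies $t(w)\le\eta+\epsilon$ with probability at least $3/4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For a fixed set $U$, the outcomes $\omega$ of $R\cap U$ with $\Pr[\cE\mid\omega]<\Pr[\cE]/2$ have total probability
\[
\sum_\omega\Pr[\omega]\Pr[\cE\mid\omega]/\Pr[\cE]\le1/2
\]
under $\Pr^*$. Let $\Pr'$ be the original product measure conditioned on the observed value of $R\cap U_\tau$. By Lemma~\ref{lem} we can fix an outcome of the first $\tau$ rounds for which both $t(w)\le\eta+\epsilon$ and $\Pr'[\cE]\ge\Pr[\cE]/2$.

Let $Z:=\prod_{B\subseteq R}w_B$. Only heavy sets disjoint from $U_\tau$ affect $Z$, and for them $\Pr'[B\subseteq R\mid\cE]=p^{|B|}w_B$. In particular $Z>0$ on $\cE$. By Jensen's inequality,
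\[
\E'Z\ge{\Pr}'[\cE]\,\exp\big(\E'[\ln Z\mid\cE]\big)={\Pr}'[\cE]\,\exp\Big(\sum_Bp^{|B|}w_B\ln w_B\Big).
\]
Now mark each $B$ independently with probability $1-w_B$. Then $\E'Z$ is the probability that no marked set lies in $R$. Regard the mark of $B$ as one more element of $B$. By~\eqref{eq:j2} and~\eqref{eq:overlap},
\[
\E'Z\le\exp\Big(-\sum_Bp^{|B|}(1-w_B)+o(L)\Big).
\]
The two bounds give $-\ln\Pr'[\cE]\ge I(w)-o(L)$. Therefore $\Lambda(\eta)\ge\Psi(\eta+\epsilon)-o(L)-\ln2$, which proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
First let $\eta\le\epsilon$, and let $w$ attain $\Psi(0)$. Every member of $\cH$ contains a set $S$ with $w_S=0$. So Harris's inequality gives
\[
\Pr[X=0]\ge\prod_{S:\,w_S=0}(1-p^{|S|})\ge e^{-\Psi(0)/(1-p)},
\]
which is enough.

Now let $\eta>\epsilon$. By~\eqref{eq:reset} and~\eqref{eq:const} there is a weighting $w$, equal to $1$ on light sets, with $I(w)\le\Psi(\eta-\epsilon)$ and $t(w)\le\eta-\epsilon/2$. Put $Z(R):=\prod_{B\subseteq R}w_B$, and let $Q$ be the measure with density $Z/\E Z$. Harris's inequality and~\eqref{eq:mass} give
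\begin{equation}\label{eq:Z}
\E Z\ge\prod_B\big(1-p^{|B|}(1-w_B)\big)\ge\exp\Big(-\sum_Bp^{|B|}(1-w_B)-o(L)\Big).
\end{equation}

For every set $S$ we have $Q[S\subseteq R]=p^{|S|}\E Z(R\cup S)/\E Z$. Also $Z(R\cup S)\le Z(R\setminus S)\prod_{B\subseteq S}w_B$ and $\E Z\ge(1-p)^{|S|}\E Z(R\setminus S)$. Hence
\begin{equation}\label{eq:dom}
Q[S\subseteq R]\le(1+o(1))\,p^{|S|}\prod_{B\subseteq S}w_B\qquad(|S|\le2k).
\end{equation}
In the other direction, $Z(R\cup B)\ge w_BZ(R)$ unless $B'\setminus B\subseteq R$ for some $B'\sim B$. This exception has $Q$-probability $o(1)$, by~\eqref{eq:dom} and~\eqref{eq:overlap}. So $Q[B\subseteq R]=(1+o(1))p^{|B|}w_B$.

Let $\zeta:=-\ln Z$, which is finite $Q$-almost surely, and let $z:=\sum_Bp^{|B|}w_B\ln(1/w_B)=O(L)$. We have just shown that $\E_Q\zeta=(1+o(1))z$. Expand $\zeta^2$ as a sum over pairs $B,B'$ and apply~\eqref{eq:dom}, noting that $x\ln(1/x)$ and $x\ln^2x$ are bounded on $[0,1]$. Disjoint pairs contribute at most $(1+o(1))z^2$ to $\E_Q\zeta^2$. The other pairs contribute $O(L)$, by~\eqref{eq:mass} and~\eqref{eq:overlap}. Thus $\var_Q\zeta=o(L^2)$, and $\zeta\ge z-o(L)$ with $Q$-probability $1-o(1)$.

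By~\eqref{eq:dom}, $\E_QX\le(1+o(1))t(w)\E X\le(\eta-\epsilon/3)\E X$, so Markov's inequality gives $Q[\cE]\ge\epsilon/3$. Consequently
\[
\Pr[\cE]\ge\E Z\cdot\E_Q[\one_{\cE}\,e^{\zeta}]\ge\E Z\cdot(\epsilon/4)\,e^{z-o(L)}.
\]
With~\eqref{eq:Z} this yields $\Lambda(\eta)\le I(w)+o(L)$.
\end{proof}

We now prove Lemma~\ref{lem}. The aim is to show that, for a typical member $A$, the number $q_\tau(A)$ is close to the product of the $q_\tau(B)$ over its heavy subsets. Order the heavy sets linearly. For $B\subseteq A\in\cH$, let $A_B$ be what is left of $A$ after deleting $B$ and all earlier heavy subsets of $A$. Let $A_\circ$ be what is left after deleting all heavy subsets. Put
\[
g_i(A,B):=q_i(B\cup A_B)-q_i(B)\,q_i(A_B)
\]
if $B\cup A_B$ is disjoint from $U_i$, and $g_i(A,B):=0$ otherwise.

\medskip
{\bf Splitting off one heavy set.} Fix $B$, and throughout this step condition on $B$ being uncoloured. This does not change the $q_i$, since the colouring is independent of $R$. Then $q_0(B),\dots,q_M(B)$ is a martingale with values in $[0,1]$, so
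\begin{equation}\label{eq:mart}
\sum_{i=0}^{M-1}\E^*\big[(q_{i+1}(B)-q_i(B))^2\big]\le1 .
\end{equation}

Fix $i<M$. Given $\cF_i$, the elements outside $U_i\cup B$ receive colour $i+1$ independently of each other and of $R$, with probability $\gamma_i:=\gamma/(1-i\gamma)\ge\gamma$. Write $\E_A$ for the average over $A$ drawn from the law of $\bA$ given $B\subseteq\bA$. Let $\sigma_A\in\{-1,0,1\}$ be the sign of $g_i(A,B)$, and define
\[
N:=\E_A\Big[\sigma_A\,(\gamma_ip)^{-|A_B|}\,\one[A_B\subseteq R\cap U_{i+1}]\Big].
\]
The signs are $\cF_i$-measurable and vanish when $A_B$ meets $U_i$. Moreover, $N$ is $\cF_{i+1}$-measurable. Hence
\begin{align*}
\E_A|g_i(A,B)|&=\E^*\big[\big(p^{-|B|}\one[B\subseteq R]-q_i(B)\big)N\,\big|\,\cF_i\big]\\
&=\E^*\big[\big(q_{i+1}(B)-q_i(B)\big)N\,\big|\,\cF_i\big].
\end{align*}

To bound $N$, let $A'$ be an independent copy of $A$. For $S\supsetneq B$, the probability that $S\subseteq A'$ is $p^{|S\setminus B|}d(S)/d(B)\le p^{|S\setminus B|}\kappa L/\beta$. Use $q_i\le1$, and sum over the possible values $S$ of $A\cap A'$. This gives
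\[
\E^*[N^2\mid\cF_i]\le\E_{A,A'}\,(\gamma p)^{-|(A\cap A')\setminus B|}\le1+\gamma^{-k}2^k\kappa L/\beta=1+o(1).
\]
By the Cauchy--Schwarz inequality and~\eqref{eq:mart}, we conclude that $\E^*\E_A|g_\tau(A,B)|\le2M^{-1/2}$.

Now drop the conditioning, multiply by $\Pr[B\subseteq\bA]$ and sum over $B$. Taking $\bA$ independent of the process, we obtain from~\eqref{eq:mass} that
\begin{equation}\label{eq:split}
\E^*\Big[\one[\bA\cap U_M=\emptyset]\sum_{B\subseteq\bA}|g_\tau(\bA,B)|\Big]\le2^{k+1}M^{-1/2}.
\end{equation}

{\bf The light remainder.} Let
\[
X_\circ:=\sum_{A\in\cH}\Pr[\bA=A]\,p^{-|A_\circ|}\one[A_\circ\subseteq R].
\]
Under the original measure, $\E X_\circ=1$. All nonempty subsets of $A_\circ$ are light. So, with $\bA'$ an independent copy of $\bA$, the parameter $\bar\Delta$ of $X_\circ$ satisfies
\[
\bar\Delta=\E\Big[\one[\bA_\circ\cap\bA'_\circ\ne\emptyset]\,p^{-|\bA_\circ\cap\bA'_\circ|}\Big]\le\E\sum_{\emptyset\ne S\subseteq\bA_\circ}d(S)\le2^k\beta/L .
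\]
By~\eqref{eq:j1} and~\eqref{eq:const}, $\Pr[X_\circ\le1-\beta^{1/3}]\le e^{-2L}$. Since $\Pr[\cE]\ge e^{-L}$, it follows that $\E^*X_\circ\ge1-\beta^{1/3}-o(1)$.

For fixed $A$ and $\tau$, and any fixed colouring in which $A$ is uncoloured, the mean of $q_\tau(A_\circ)$ is $p^{-|A_\circ|}\Pr^*[A_\circ\subseteq R]\le1$. Therefore
\begin{equation}\label{eq:rem}
\E^*\big[\one[\bA\cap U_M=\emptyset]\,(1-q_\tau(\bA_\circ))\big]\le1-\E^*X_\circ\le\beta^{1/3}+o(1).
\end{equation}

{\bf Combining the estimates.} Call $A$ \emph{good} if it is uncoloured and its heavy subsets are pairwise disjoint. By~\eqref{eq:overlap}, the probability that $\bA$ is not good is at most
\[
k/M+\sum_{B\sim B'}p^{|B\cup B'|}d(B\cup B')\le k/M+\kappa\cdot o(L)=k/M+o(1).
\]
Let $r(A):=1-q_\tau(A_\circ)+\sum_{B\subseteq A}|g_\tau(A,B)|$ if $A$ is good, and $r(A):=1$ otherwise. Then
\[
\prod_{\emptyset\ne S\subseteq A}w_S\le\one[A\cap U_\tau=\emptyset]\,q_\tau(A)+r(A).
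\]
For good $A$ this follows by splitting off the heavy subsets in order, using $q_\tau\le1$. For other $A$ it is trivial.

Average over $A$ with the law of $\bA$. The left side becomes $t(w)$. The first term on the right becomes at most $\E^*[X\mid\cF_\tau]/\E X$, which is at most $\eta$ because $\cE$ always holds. The average of $r$ is nonnegative, and by~\eqref{eq:split}, \eqref{eq:rem} and~\eqref{eq:const} its expectation is at most $\epsilon/5+o(1)\le\epsilon/4$. Markov's inequality completes the proof of Lemma~\ref{lem}.\qed

\section{Proof of Theorem~\ref{thm:sub}}

Isolated vertices of $H$ do not affect $X/\E X$, so assume there are none. Write $p=n^{-\alpha}$. For a subgraph $F$ that is not critical, the affine function $(v_F-\alpha e_F)-(v_*-\alpha e_*)$ is nonnegative on $[\alpha_{j-1},\alpha_j]$ and is not identically zero. It is therefore at least a positive constant times the distance from $\alpha$ to the nearer endpoint. The same holds for $f$. By the definition of a phase, it follows that $\Phi=n^{v_*}p^{e_*}\to\infty$, that $\E Y=\Theta(\Phi)$, and that $\mu_F\gg\Phi$ for every noncritical $F$.

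Let $\Omega:=E(K_n)$, and let $\cH$ consist of the copies of $H$, with unit weights. Then $d(S)=\Theta(1/\mu_F)$ if $S$ is a copy of a subgraph $F$ of $H$, and $d(S)=0$ otherwise. So $d(S)=o(1/\Phi)$ unless $S$ is a block. All blocks have the same size, and hence $\kappa=o(1/\Phi)$.

Take $L:=2\E Y$. Giving weight $0$ to every block shows that $\Psi\le\E Y$. Harris's inequality gives $\Lambda(\eta)\le-\ln\Pr[Y=0]\le L$. Thus both parts of Theorem~\ref{thm:main} apply for every fixed $\epsilon$ and all large $n$.

\medskip
{\bf The case $\eta>0$.} Multiplying a kernel by $1-a$ multiplies $t(W)$ by $(1-a)^\ell$. It changes $\bar I(W)$ by an amount that tends to $0$ with $a$, uniformly in $W$. So the monotone function $\rho$ is continuous on $(0,1]$, and it suffices to show that $\Psi(\eta)/\E Y\to\rho(\eta)$ for $\eta\in(0,1)$.

By~\eqref{eq:reset}, we may restrict to weightings that equal $1$ off the blocks, at the price of changing $\eta$ by $o(1)$. For such a weighting, and a uniformly random injection $\phi:V(H)\to[n]$,
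\[
t(w)=\E\prod_iw_{\phi(J_i)},\qquad I(w)=\E Y\cdot\sum_i\theta_i\,\E\,h(w_{\phi(J_i)}).
\]
Given $w$, define $W_i(x):=w_{\phi(J_i)}$ if the map $\phi(v):=\lceil nx_v\rceil$ is injective on $V(J_i)$, and $W_i(x):=1$ otherwise. This is a kernel with $t(W)=t(w)+O(1/n)$ and $\bar I(W)=I(w)/\E Y+O(1/n)$.

Conversely, given a kernel $W$, take independent uniform $x_1,\dots,x_n\in[0,1]$ and set
\begin{equation}\label{eq:sample}
w_{\phi(J_i)}:=W_i\big((x_{\phi(v)})_{v\in V(J_i)}\big).
\end{equation}
The symmetry of $W$ makes this well defined. The quantities $t(w)$ and $I(w)/\E Y$ have means $t(W)$ and $\bar I(W)$, and variances $O(1/n)$. The two constructions and the continuity of $\rho$ give $\Psi(\eta)/\E Y\to\rho(\eta)$.

\medskip
{\bf The case $\eta=0$, and part (a).} Give weight $0$ to the blocks outside an optimal selection, and weight $1$ to all other sets. This shows that $\Psi(0)\le(1-\pi_n)\E Y$. Since $\Lambda(0)\ge\Lambda(\eta)$ for all $\eta>0$, we obtain
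\[
\rho(0)\le\liminf\frac{\Lambda(0)}{\E Y}\le\limsup\frac{\Lambda(0)}{\E Y}\le1-\pi .
\]

The inequality $\rho(0)\ge1-\pi$ follows by the supersaturation argument of Erd\H os and Simonovits~\cite{ES}. Let $t(W)\le\eta$, and fix $a\in(0,1)$ and $N\ge v_H$. Weight the blocks of $K_N$ as in~\eqref{eq:sample}, and select those of weight at least $a$. The probability that some copy of $H$ has all its critical subgraphs selected is at most $N^{v_H}\eta a^{-\ell}$. If there is no such copy, the selected proportion is at most $\pi_N$. Since $h$ is decreasing on $[0,1]$,
\[
\bar I(W)\ge h(a)\big(1-\pi_N-N^{v_H}\eta a^{-\ell}\big).
\]
Let $\eta\to0$, and then $a\to0$ and $N\to\infty$.

\medskip
{\bf Part (b).} Let $\bar W$ be the constant kernel with $\bar W_i=\int W_i$. Put $\xi:=\sum_i\|W_i-\bar W_i\|_2^2$ and $\theta:=\min_i\theta_i$. Since $h''\ge1$ on $(0,1]$, we have $\bar I(W)\ge\bar I(\bar W)+\theta\xi/2$.

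If the critical subgraphs are vertex-disjoint, then $t(W)=t(\bar W)$, so constant kernels are optimal. Suppose instead that $J_1$ and $J_2$ share a vertex. They share no edge, for their common edges would form a noncritical graph $F$, and then $\mu_{J_1\cup J_2}\le\Phi^2/\mu_F\ll\Phi$. Hence $\mu_{J_1\cup J_2}\le\Phi^2/n$. The union is not critical, so $\Phi\gg n$.

In general, consider $t$ along the segment from $\bar W$ to $W$. Its first derivative at $\bar W$ is zero. Its second derivative is at most $\ell\xi$ in absolute value, by the Cauchy--Schwarz inequality. So $t(W)\ge t(\bar W)-\ell\xi/2$. Consequently, for $0\le a\le\theta/(2\ell)$, the functional $\bar I+at$ is minimized by a constant kernel.

The same bounds on second derivatives make this functional strictly convex on the constant kernels. Its minimizer is therefore unique and continuous in $a$. The minimizer has $t=1$ when $a=0$. It has $t<1$ when $a>0$, because $h'(1)=0$. Thus every $\eta$ close to $1$ is the value of $t$ at one of these minimizers, which then attains $\rho(\eta)$.

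Finally, if the $J_i$ are isomorphic, a constant kernel is a single number $x$, with $t=x^\ell$ and $\bar I=h(x)$.\qed

\medskip
{\bf The example~\eqref{eq:ex}.} Let $3/5<\alpha<2/3$. For $K_{2,3}$ we have $v-\alpha e=5-6\alpha>1$. Its proper subgraphs on $2,3,4,5$ vertices have at most $1,2,4,5$ edges, so they give larger values. A subgraph of $H$ with edges in both copies gives at least $2(5-6\alpha)-1>5-6\alpha$. Hence the two copies of $K_{2,3}$ are the critical subgraphs, and $\E Y\sim n^5p^6/12$.

Consider a selection of blocks of $K_N$ as in the definition of $\pi_N$. Let $V_3$ be the set of vertices that have degree $3$ in more than $CN^3$ selected blocks, where $C$ is a large constant. Define $V_2$ in the same way for degree $2$. Any two vertices lie in $O(N^3)$ blocks, so a vertex of $V_2\cap V_3$ would give two selected blocks forming a copy of $H$. Thus $V_2$ and $V_3$ are disjoint.

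All but $O(N^4)$ selected blocks have their side of size two in $V_3$ and their side of size three in $V_2$. Conversely, for any partition $V_2\cup V_3$ of the vertices, all blocks of this form may be selected. So $\pi=\max_xx^2(1-x)^3=108/3125$.

\section{Proof of Theorem~\ref{thm:gauss}}

Scale the weights so that $\E X=1$, and write $\sigma^2:=\var(X)$. Since $p\to0$, the parameter $\bar\Delta$ of $X$ is $(1+o(1))\sigma^2$. Let $s\ge0$ satisfy $sd_{\max}=o(1)$, and let $Q_s$ be the measure with density proportional to $e^{-sX}$. By Harris's inequality, an increasing function has no larger mean under $Q_s$ than under the original measure.

For $|S|\le2k$ put
\[
\partial_S:=X(R\cup S)-X(R),\qquad V_S:=\sum_{A:\,A\cap S\ne\emptyset}c_A\one[A\setminus S\subseteq R].
\]
Then $0\le\partial_S\le V_S$. Summing over the value of $A\cap S$ gives $\E V_S\le4^kd_{\max}$. Hence
\begin{equation}\label{eq:tilt}
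Q_s[S\subseteq R]=p^{|S|}\,\E_{Q_s}e^{-s\partial_S}=(1-o(1))\,p^{|S|}.
\end{equation}
For $A\in\cH$, this estimate and $p\to0$ give
\[
\E_{Q_s}\partial_A=\sum_{A':\,A'\cap A\ne\emptyset}c_{A'}\big(Q_s[A'\setminus A\subseteq R]-Q_s[A'\subseteq R]\big)=(1+o(1))\E V_A .
\]
Also $\E[V_A\mid A'\setminus A\subseteq R]\le\E V_{A\cup A'}\le4^kd_{\max}$, so that $\E_{Q_s}\partial_A^2\le\E V_A^2\le4^kd_{\max}\E V_A$. It follows that $\E_{Q_s}e^{-s\partial_A}=1-(1+o(1))s\E V_A$.

Substitute this into the first equality of~\eqref{eq:tilt} and sum over $A$. Since $\sum_Ac_Ap^{|A|}\E V_A=\bar\Delta$, we obtain $\E_{Q_s}X=1-(1+o(1))s\sigma^2$. Now integrate over $s$ from $0$ to $u\lambda/\sigma$, where $u>0$ is fixed. With $Z:=(1-X)/(\lambda\sigma)$, this gives
\[
\ln\E e^{u\lambda^2Z}=(u^2/2+o(1))\lambda^2 .
\]

Markov's inequality with $u=1$ yields $\Pr[Z\ge1]\le e^{-(1/2+o(1))\lambda^2}$. For the reverse bound, fix $u>1$ and tilt the measure by $e^{u\lambda^2Z}$. Markov's inequality and the last display, applied at values on either side of $u$, show that $Z\to u$ in probability under the tilted measure. Undoing the tilt gives $\Pr[Z\ge1]\ge e^{-(u^2/2+o(1))\lambda^2}$. Let $u\downarrow1$.\qed

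\section{Concluding remarks}

The hypothesis on $\kappa$ in Theorem~\ref{thm:main} cannot be dropped. Let $\Omega$ consist of $N$ groups of $1/p$ elements each, and let $\cH$ consist of the pairs inside a group. Then $\Lambda(0)\sim(1-\ln2)N$, whereas $\Psi(\eta)/N$ is close to $1/2$ for small $\eta$. Here $\kappa$ has order $1/N$.

For subgraph counts with fixed $\eta$, Theorem~\ref{thm:sub} leaves out the windows $p=\Theta(n^{-\alpha_j})$. Theorem~\ref{thm:main} still applies in a window with $\Phi\to\infty$ if no two nested subgraphs both have $\mu_F=O(\Phi)$, and other windows are treated in~\cite{JPPS,JPPS2,KP}. We have not found a formula that covers all windows for all $H$. Does $\Lambda(\eta)/\Phi$ converge for every $H$ when $p=cn^{-\alpha_j}$?

Apart from the example, our proofs never use the fact that an edge has two vertices. Theorem~\ref{thm:sub} therefore holds, with the same definitions, for copies of any uniform hypergraph in the binomial random hypergraph. Already for graphs, part (a) leads to Tur\'an problems for configurations of blocks that pairwise share at most one vertex. Which numbers occur as $\pi$ in this way, and can $\pi$ be irrational?

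\end{document}
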